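\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\fF}{\mathfrak F}
\newcommand{\db}{\bar\partial}
\newcommand{\pair}[1]{\langle#1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
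\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[The monodromy orbit of a local system]{The genus and gonality of the monodromy orbit\\ of a local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A local system on a fiber of an algebraic family over a curve defines a covering of the base, which is finite if the monodromy orbit of the local system is finite. We study these coverings for local systems of any fixed rank, over all fields at once. If the genus is at least two, the degree is bounded by a multiple of the genus. The coverings of bounded gonality lie in finitely many towers induced from $\C^*$ or an elliptic curve. For semisimple local systems on projective fibers, bounded gonality implies bounded degree. The results apply to all linear representations of the groups of trigonal curves and to Hurwitz curves.
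\end{abstract}

\maketitle

\section{Introduction}

The roots of the Alexander polynomials of trigonal curves, in all characteristics, were found by Degtyarev~\cite{D1,D2}. A root~$\xi$ gives rise to a triangular representation of rank two of the group of the curve, and the stabilizer of this representation in the modular group must have genus zero. This condition is very restrictive: apart from the cases where $-\xi$ has order at most~$6$, only finitely many pairs $(p,\xi)$ occur.

We show that restrictions of this kind hold for representations of arbitrary rank, with the trigonal curve replaced by any algebraic family over a curve, and with the genus replaced by the gonality. In this generality the monodromy acts nonlinearly, and no spectral gap is known.

\subsection{Principal results}\label{s.results}
Let $B$ be a smooth connected complex algebraic curve, and let $\Gamma:=\pi_1(B)$. A subgroup $H\subset\Gamma$ defines a covering $B_H\to B$. If $H$ has finite index, we denote by $g(H)$ and $\gon(H)$ the genus and gonality of the smooth completion~$\bar B_H$.

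A \emph{family} over~$B$ is a morphism $\pi\colon U=\bar U\smallsetminus D\to B$, where $\bar U\to B$ is smooth and projective with connected fibers and $D$ is a relative simple normal crossing divisor, possibly empty. Let $\Pi$ be the fundamental group of a fiber of~$\pi$. A \emph{representation of rank~$r$} is a homomorphism $\rho\colon\Pi\to\GL(r,\Bbbk)$, where $\Bbbk$ is an algebraically closed field of any characteristic. The monodromy $\Gamma\to\Out\Pi$ acts on the isomorphism classes of representations, and we denote by $\Gamma_\rho$ the stabilizer of the class of~$\rho$. The \emph{local eigenvalues} of~$\rho$ are the eigenvalues of the images of the meridians of~$D$.

\begin{definition}
A subgroup $N\subset\Gamma$ is \emph{toral} if
\[
N=\Ker[\varphi_*\colon\Gamma'\to\pi_1(T)],
\]
where $\Gamma'\subset\Gamma$ has finite index, $T$ is a point, $\C^*$, or an elliptic curve, and $\varphi\colon B_{\Gamma'}\to T$ is a morphism.
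\end{definition}

If $\varphi$ is constant, $N$ has finite index. Otherwise, the finite index subgroups containing~$N$ form an infinite tower. Its curves are dominated by pull-backs of the isogenies of~$T$, so their gonality is at most $2\deg\varphi$. The first theorem states that there is no other source of small gonality.

\begin{theorem}\label{th.main}
Fix a family $U\to B$ and a rank~$r$, and consider all representations~$\rho$ of rank~$r$, over all fields, whose orbit is finite.
\begin{enumerate}
\item There is a constant~$C$ such that
\[
[\Gamma:\Gamma_\rho]\le C\bigl(g(\Gamma_\rho)-1\bigr)\quad\text{whenever}\quad g(\Gamma_\rho)\ge2.
\]
\item For each~$\gamma$, there is a finite set of toral subgroups such that every stabilizer with $\gon(\Gamma_\rho)\le\gamma$ contains one of them.
\end{enumerate}
\end{theorem}

This theorem is proved in \S\ref{S.proof}. The same conclusions hold for the stabilizers of points under any action of~$\Gamma$ on a separated Noetherian scheme, see Theorem~\ref{th.groups} and Example~\ref{ex.scheme}.

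For semisimple representations, the infinite towers disappear.

\begin{theorem}\label{th.ss}
Fix a family $U\to B$ and positive integers $r$, $e$, $\gamma$. There is a constant~$M$ with the following property. Let $\rho$ be a semisimple representation of rank~$r$, over any field, whose local eigenvalues are $e$-th roots of unity. If the orbit of~$\rho$ is finite and $\gon(\Gamma_\rho)\le\gamma$, then $[\Gamma:\Gamma_\rho]\le M$.
\end{theorem}

For projective fibers, the condition on the local eigenvalues is void. Together, the two theorems bound the degree of such an orbit by a multiple of $g(\Gamma_\rho)+1$.

Theorem~\ref{th.ss} rests on a statement of Liouville type. Recall that a Riemann surface is \emph{parabolic} if all positive superharmonic functions on it are constant.

\begin{theorem}\label{th.Liouville}
Let $\rho$ be a semisimple representation whose local eigenvalues are roots of unity. If $\Gamma_\rho$ contains a subgroup~$N$ such that $B_N$ is parabolic, then the orbit of~$\rho$ is finite.
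\end{theorem}

A representation over a subring $R\subset\C$ \emph{specializes} to~$\rho$ if it is taken to~$\rho$ by a ring homomorphism $R\to\Bbbk$.

\begin{addendum}\label{ad.lift}
Given the family, $r$, and~$\gamma$, there is a number~$p_0$ such that every representation of rank~$r$ in characteristic $p>p_0$ with a finite orbit of gonality at most~$\gamma$ is a specialization of a complex representation whose class is fixed by a toral subgroup. In the setting of Theorem~\ref{th.ss}, with $p_0$ depending on~$e$ as well, the complex representation can be chosen so that its semisimplification has a finite orbit.
\end{addendum}

Now, let $C$ be a non-isotrivial trigonal curve in a Hirzebruch surface, not necessarily proper or irreducible. Its affine fundamental group $\pi^{\rm aff}(C)$ is a quotient of the free group $\fF=\pair{\alpha_1,\alpha_2,\alpha_3}$ of a generic fiber, see~\cite{D2}. The modular group $\PSL(2,\Z)\subset\Out\fF$ acts on the classes of representations of~$\fF$.

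\begin{corollary}\label{cor.trigonal}
Let $\rho$ be a representation of $\pi^{\rm aff}(C)$ of rank~$r$ over a field of characteristic $p\ge0$, regarded as a representation of~$\fF$.
\begin{enumerate}
\item If $p$ exceeds a bound depending on~$r$ only, then $\rho$ is a specialization of a complex representation of~$\fF$ on whose orbit the modular group acts through a virtually abelian group.
\item If $\rho$ is semisimple and the eigenvalues of the images of $\alpha_1$, $\alpha_2$, $\alpha_3$, and $\alpha_1\alpha_2\alpha_3$ are $e$-th roots of unity, then the stabilizer of~$\rho$ belongs to a finite list of genus zero subgroups of the modular group. This list depends on $r$ and~$e$ only.
\end{enumerate}
\end{corollary}

For the next statement, consider the Hurwitz curves over the $\lambda$-line which parametrize Galois coverings either of~$\PP^1$, branched at $0,1,\infty,\lambda$, or of the Legendre elliptic curve, branched at the origin.

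\begin{corollary}\label{cor.Hurwitz}
Fix $r\ge2$ and~$e$. Let the Galois group run over the groups $\SL(r,\F_q)$ for all prime powers $q=p^k$, and assume that the prime-to-$p$ parts of the ramification indices divide~$e$. Then the gonality of a component of the Hurwitz curve tends to infinity with its degree. In particular, for each~$d$, a component of sufficiently large degree has only finitely many points of degree at most~$d$ over any number field of definition.
\end{corollary}

Theorems~\ref{th.ss} and~\ref{th.Liouville}, the addendum, and the corollaries are proved in \S\ref{S.ss}.

\begin{remark}
Neither hypothesis on~$\rho$ in Theorem~\ref{th.ss} can be dropped. Let $T$ be an elliptic curve, $B=T\smallsetminus\{0\}$, and $U_b=T\smallsetminus\{0,b\}$. Consider a homomorphism $H_1(U_b)\to\Z/m$ taking the meridian of~$b$ to~$1$. Moving $b$ along a loop changes it by the intersection index with this loop. Hence its orbit has length~$m^2$, and the corresponding covering is an isogeny of~$T$. It remains to compose the homomorphism with a faithful character of~$\Z/m$ or, if $m=p$ is a prime, with a faithful unipotent representation of rank two in characteristic~$p$.
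\end{remark}

\subsection{Earlier work}
The prototype of these results is Rademacher's conjecture that there are finitely many congruence subgroups of each genus. It was proved by Dennin~\cite{Dennin}; linear bounds for the genus and gonality are due to Zograf~\cite{Zograf} and Abramovich~\cite{Abramovich}. For coverings defined by \emph{linear} actions of~$\Gamma$, the growth of the gonality was established by Cadoret and Tamagawa~\cite{CT} and by Ellenberg, Hall, and Kowalski~\cite{EHK}. For $r=1$ and projective fibers, Theorem~\ref{th.ss} concerns torsion points of an abelian scheme and belongs to this circle of results. For traceless abelian schemes, Looper and Yap~\cite{LY} have obtained a torsion bound independent of the family. In rank two, the triangular representations of~$\fF$ are studied in~\cite{D0,D1,D2,Ucer}, and the genus of the moduli curves of $\SL(2,\F_p)$-coverings of elliptic curves is estimated by Chen~\cite{Chen1,Chen2}. I am not aware of earlier general results in higher rank.

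Several tools are borrowed. Limits of coverings are taken in the sense of Benjamini and Schramm~\cite{BS}, in the language of invariant random subgroups~\cite{AGV}; Raimbault~\cite{Raimbault} applied such limits to the genus of congruence orbifolds. The use of Galois conjugates of a function of small degree in \S\ref{s.abelian} follows~\cite{Poonen,CT}. For harmonic maps to smooth targets, the plurisubharmonicity of the energy is due to Toledo~\cite{Toledo}, and the plurisuperharmonicity of its reciprocal to Kim, Wan, and Zhang~\cite{KWZ}. We need the latter property for punctured curves and for buildings, and we prove it in \S\ref{S.energy}.

\subsection{Open problems}
The constants obtained here are not effective, and the proof gives no rate for the growth of the gonality. The constants also depend on the family. For trigonal curves this does no harm, as every such curve is compared with one family over the $j$-line. For $n$-gonal curves with $n\ge4$, one would need bounds uniform over all rational curves in a moduli space of higher dimension; such bounds are not proved here. It would also be interesting to describe all infinite towers that occur in Theorem~\ref{th.main}.

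\subsection{Contents of the paper}
In \S\ref{S.groups}, we isolate a finiteness property of the stabilizers~$\Gamma_\rho$ and show that it forces their limits to be almost normal subgroups. In \S\ref{S.proof}, we prove Theorem~\ref{th.main}: the genus bound follows from the Riemann--Hurwitz formula in the limit, while bounded gonality makes the limit recurrent, hence virtually abelian. The energy of harmonic sections is studied in \S\ref{S.energy}. In \S\ref{S.ss}, it is used to rule out the infinite towers. Results quoted without proof carry a reference in the header.

\section{Noetherian sets of subgroups}\label{S.groups}

\subsection{The definition}
A set~$\cS$ of subgroups of~$\Gamma$, closed under conjugation, is called \emph{Noetherian} if every subgroup $K\subset\Gamma$ has a finite subset~$W$ such that
\begin{equation}\label{eq.W}
H\in\cS\ \text{ and }\ H\supset W\quad\Longrightarrow\quad H\supset K.
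\end{equation}

\begin{example}\label{ex.scheme}
Let $\Gamma$ act on a separated Noetherian scheme~$X$. The stabilizers of the points of~$X$, with values in arbitrary rings, form a Noetherian set. Indeed, the fixed loci of the elements of~$K$ are closed subschemes, and their intersection is that of finitely many of them.
\end{example}

\begin{theorem}\label{th.groups}
Let $\cS$ be a Noetherian set of subgroups of $\Gamma=\pi_1(B)$, and let $H$ run over the members of~$\cS$ of finite index.
\begin{enumerate}
\item There is a constant~$C$ such that $[\Gamma:H]\le C(g(H)-1)$ whenever $g(H)\ge2$.
\item For each~$\gamma$, there is a finite set of toral subgroups such that every $H$ with $\gon(H)\le\gamma$ contains one of them.
\end{enumerate}
\end{theorem}

This theorem is proved in \S\ref{S.proof}.

\subsection{Stabilizers of representations}\label{s.reps}
The group $\Pi$ is finitely generated, so $X:=\Hom(\Pi,\GL(r))$ is an affine scheme of finite type over~$\Z$. It carries commuting actions of $\GL(r)$ and $\Aut\Pi$. We call a subset of~$X$ \emph{invariant} if it is preserved by both actions, and we give locally closed subsets the reduced structure.

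Since conjugacy is not a closed relation, Example~\ref{ex.scheme} does not apply directly. We use an invariant version of Rosenlicht's stratification.

\begin{lemma}\label{lem.strata}
The scheme~$X$ is a finite disjoint union of invariant locally closed subsets~$Y$ such that conjugacy is a closed relation in each $Y\times_\Z Y$.
\end{lemma}

\begin{proof}
By Noetherian induction, it suffices to find, in a given invariant closed subset~$Y$, an invariant dense open subset with this property. The dimension of the $\GL(r)$-orbit through a point is a constructible function. The largest open subset of~$Y$ on which this function is locally constant is dense and invariant; we replace $Y$ with this subset.

The conjugacy relation $\cR\subset Y\times_\Z Y$ is the image of $\GL(r)\times Y$, so it is constructible. Let $Z$ be the projection of $\bar\cR\smallsetminus\cR$ to the first factor, and let $\eta$ be the generic point of a component of~$Y$. Each point of~$\bar\cR$ is a specialization of a point of~$\cR$. If the former point lies over~$\eta$, so does the latter. Thus, the fiber of~$\bar\cR$ over~$\eta$ is the closure, in $Y\times\operatorname{Spec}\kappa(\eta)$, of the orbit of~$\eta$. This closure is connected, and its boundary consists of orbits of smaller dimension. Since the dimension is locally constant, the boundary is empty, and $\eta\notin Z$.

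The set $Z$ is constructible and invariant, and it contains no generic point of~$Y$. Hence $Y\smallsetminus\bar Z$ is the required subset.
\end{proof}

\begin{corollary}\label{cor.Noether}
The stabilizers $\Gamma_\rho$ of all representations of rank~$r$, over all fields, form a Noetherian set. For any subgroup $K\subset\Gamma$, the representations with $\Gamma_\rho\supset K$ are the geometric points of a constructible subset of~$X$.
\end{corollary}

\begin{proof}
For $\sigma\in\Aut\Pi$, the points $\rho$ of a stratum~$Y$ such that $\rho\circ\sigma\cong\rho$ form a closed subset of~$Y$, which depends only on the outer class of~$\sigma$. The intersection of these subsets over all elements of~$K$ is that over a finite subset $W_Y\subset K$. Take $W=\bigcup_YW_Y$.
\end{proof}

\subsection{Limits}\label{s.limits}
The set $\Sub\Gamma\subset\{0,1\}^\Gamma$ of all subgroups of~$\Gamma$ is compact and metrizable in the product topology. If $H$ has finitely many conjugates, we denote by $\mu_H$ the uniform probability measure on the set of these conjugates.

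\begin{lemma}\label{lem.limit}
Let $\cS$ be Noetherian, and let $H_\nu\in\cS$ be a sequence of finite index subgroups. After passing to a subsequence and replacing each $H_\nu$ with a conjugate, there is a subgroup $K\subset\Gamma$ with finitely many conjugates such that
\[
K\subset H_\nu\ \text{ for all }\nu,\qquad\text{and}\qquad\mu_{H_\nu}\to\mu_K\ \text{ weakly}.
\]
\end{lemma}

\begin{proof}
First, we show that the closure $\bar\cS\subset\Sub\Gamma$ is countable. Let $K\in\bar\cS$, and let $W\subset K$ be as in~\eqref{eq.W}. For each $g\notin K$, some member of~$\cS$ contains~$W$ and does not contain~$g$. Hence $K$ is the intersection of all members of~$\cS$ containing~$W$, so $K$ is determined by a finite subset of~$\Gamma$.

Pass to a subsequence such that $\mu_{H_\nu}$ converges to a probability measure~$\mu$. This measure is invariant under conjugation and is supported on the countable set~$\bar\cS$. Therefore, it is purely atomic, and each atom has finitely many conjugates.

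Let $K$ be an atom, with $W$ as in~\eqref{eq.W}. The subgroups containing~$W$ form an open set of positive measure. Hence, for all large~$\nu$, some conjugate of~$H_\nu$ contains~$W$, and therefore~$K$. Then every conjugate of~$H_\nu$ contains a conjugate of~$K$. This is a closed condition, so every atom of~$\mu$ contains a conjugate of~$K$.

By symmetry, for any other atom~$K'$, we have $K\supset aK'a^{-1}\supset bKb^{-1}$ for some $a,b\in\Gamma$. A positive power of~$b$ normalizes~$K$, so these inclusions are equalities. Thus, $\mu=\mu_K$.
\end{proof}

\section{Proof of Theorems~\ref{th.main} and~\ref{th.groups}}\label{S.proof}

By Corollary~\ref{cor.Noether}, Theorem~\ref{th.main} is a special case of Theorem~\ref{th.groups}, which we now prove. A \emph{cusp} of a curve is a point added in its smooth completion.

\subsection{The genus}
Assume that statement~(1) fails. Then there is a sequence $H_\nu\in\cS$ such that $g(H_\nu)\ge2$ and $(g(H_\nu)-1)/[\Gamma:H_\nu]\to0$. Let $K$ be given by Lemma~\ref{lem.limit}.

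For each cusp~$s$ of~$B$, fix a loop about it, also denoted by~$s$. For a subgroup $L\subset\Gamma$, let $o_s(L)$ be the least $m\ge1$ such that $s^m\in L$, or $\infty$ if there is none. The function $1/o_s$ is continuous on $\Sub\Gamma$. If $H$ has finite index, the number of points of $\bar B_H$ over~$s$ equals $[\Gamma:H]\int o_s^{-1}d\mu_H$. Hence
\begin{equation}\label{eq.RH}
\frac{2g(H)-2}{[\Gamma:H]}=-\chi(B)-\sum_s\int\frac{d\mu_H}{o_s}.
\end{equation}

Let $\Gamma'$ be the normalizer of~$K$, and let $B':=B_{\Gamma'}$. For a cusp $s'$ of~$B'$, denote by $e(s')\le\infty$ the order in $\Gamma'/K$ of a loop about~$s'$. A cusp~$s'$ with ramification index~$w$ over~$s$ accounts for $w$ conjugates of~$K$, each having $o_s=w\,e(s')$. Passing to the limit in~\eqref{eq.RH}, we obtain
\[
\chi(B')+\sum_{s'}\frac1{e(s')}=0.
\]
Since $H_\nu\supset K$, the ramification indices of $\bar B_{H_\nu\cap\Gamma'}\to\bar B'$ over~$s'$ are at most $e(s')$. Thus, the Euler characteristic of $\bar B_{H_\nu\cap\Gamma'}$ is non-negative. This curve dominates $\bar B_{H_\nu}$, so $g(H_\nu)\le1$, a contradiction.

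\subsection{Random walks}\label{s.walks}
We need two known results.

\begin{theorem}[see \cite{Korevaar,GNY}]\label{th.Korevaar}
There is an absolute constant~$C$ with the following property. For any finite non-atomic Borel measure~$m$ on~$\PP^1$ and any $k\ge1$, there are $k$ Lipschitz functions $u_j$ on~$\PP^1$ with disjoint supports such that
\[
\int|\nabla u_j|^2\le C,\qquad\int u_j^2\,dm\ge\frac{m(\PP^1)}{Ck}.
\]
\end{theorem}

\begin{theorem}[Varopoulos, see \cite{Woess}]\label{th.Var}
Recurrence of the simple random walk is a quasi-isometry invariant of connected graphs of bounded valency. A finitely generated group with a recurrent Cayley graph is finite or has a finite index subgroup isomorphic to $\Z$ or~$\Z^2$.
\end{theorem}

Fix a finite symmetric generating set $\Sigma\subset\Gamma$. Consider the random walk on~$\Gamma$ whose step is trivial with probability~$\frac12$ and uniformly distributed in~$\Sigma$ otherwise. Let $p_t(L)$ be the probability that the walk is in the subgroup~$L$ after $t$ steps. This is a continuous function on $\Sub\Gamma$.

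\begin{lemma}\label{lem.return}
There is a constant $c>0$, depending only on $B$ and~$\Sigma$, such that, if $H$ has index~$n$ and $\gon(H)\le\gamma$, then
\[
\int p_t\,d\mu_H\ge\frac c{\gamma t}\qquad\text{for }1\le t\le\frac{cn}\gamma.
\]
\end{lemma}

\begin{proof}
Below, $C$ stands for various constants depending only on $B$ and~$\Sigma$. Fix a conformal metric on~$B$. In the universal covering, choose a small disk~$\Omega_0$, embedded in~$B$, and scale the metric so that $\Omega_0$ has unit area. Choose also a relatively compact smooth connected domain $\Omega$ containing $\Omega_0$ and all $s\Omega_0$, $s\in\Sigma$.

Let $m$ be the area measure on the union of the $n$ images in~$B_H$ of the disks $g\Omega_0$. For a Lipschitz function~$u$ on~$\bar B_H$, denote by $\mathcal D(u)$ its Dirichlet integral and by $\bar u(Hg)$ its average over $g\Omega_0$. Apply the Poincar\'e inequality on each $g\Omega$ and sum over the cosets. The images of these domains cover $B_H$ with bounded multiplicity, so
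\begin{equation}\label{eq.Poincare}
\pair{(1-P)\bar u,\bar u}\le C\mathcal D(u),\qquad\int u^2dm\le2\|\bar u\|^2+C\mathcal D(u).
\end{equation}
Here $P$ is the transition operator of the walk on $H\backslash\Gamma$; it is self-adjoint and satisfies $0\le P\le1$.

Let $f\colon\bar B_H\to\PP^1$ be a non-constant map of degree at most~$\gamma$. Apply Theorem~\ref{th.Korevaar} to~$f_*m$. The Dirichlet integral is conformally invariant, so the functions $u_j\circ f$ span a space of dimension~$k$ on which
\[
\mathcal D(u)\le\frac{C\gamma k}n\int u^2dm.
\]
By~\eqref{eq.Poincare}, there is a constant $C_1$ such that, for $k\le n/(C_1\gamma)$, the map $u\mapsto\bar u$ is injective on this space and $\pair{(1-P)\bar u,\bar u}\le(C_1\gamma k/n)\|\bar u\|^2$.

Take $k=\lfloor n/(2C_1\gamma t)\rfloor$. Then $P$ has at least $k$ eigenvalues not less than $1-1/(2t)$, and $\tr P^t\ge k/2$. Since $\int p_t\,d\mu_H=n^{-1}\tr P^t$, the lemma follows.
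\end{proof}

\subsection{Abelian coverings}\label{s.abelian}

\begin{lemma}\label{lem.abelian}
Given a curve~$B$ and a number~$\gamma$, there is a finite set of toral subgroups of~$\Gamma$ such that every normal subgroup~$H$ with $\Gamma/H$ finite abelian and $\gon(H)\le\gamma$ contains one of them.
\end{lemma}

\begin{proof}
Finite index subgroups are toral, and there are finitely many of each index. Thus, we can assume that $A:=\Gamma/H$ is large compared to~$\gamma$.

Let $f\in\C(B_H)$ be a non-constant function of degree at most~$\gamma$, and let $L$ be the field generated by its $A$-conjugates. Then $[\C(B_H):L]\le\gamma$, and $L$ is generated by at most $1+\log_2\gamma$ of the conjugates. Castelnuovo's inequality \cite[Theorem~3.11.3]{Stichtenoth} reads
\[
g(L_1L_2)\le n_1g(L_1)+n_2g(L_2)+(n_1-1)(n_2-1),\qquad n_i:=[L_1L_2:L_i].
\]
Applying it repeatedly, we bound in terms of~$\gamma$ the genus of the smooth projective curve~$Z$ with function field~$L$.

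The kernel $A_0$ of the action of~$A$ on~$Z$ has order at most~$\gamma$. Hence $\bar A:=A/A_0$ is a large abelian group of automorphisms of~$Z$. By Hurwitz's bound, $Z$ has genus at most one. The induced map $\varphi\colon\bar B\to Z/\bar A$ has degree at most~$\gamma$. There are two cases.

If $Z$ has genus one, $\bar A$ acts by translations, since an abelian group of automorphisms containing a non-translation has order at most~$24$. Then $Z\to T:=Z/\bar A$ is unramified.

If $Z=\PP^1$, then $\bar A$ is cyclic and the quotient map is $z\mapsto z^m$ with $m>\gamma$. Since $B_H\to B$ is unramified, the order of~$\varphi$ at any point of~$B$ is divisible by~$m$. As $\deg\varphi<m$, this order is zero. Thus, $\varphi$ maps $B$ to $T:=\C^*$.

In both cases, the homomorphism $\Gamma\to\bar A$ factors through $\varphi_*\colon\Gamma\to\pi_1(T)$. Furthermore, there are finitely many possibilities for $\Ker\varphi_*$. For $T=\C^*$, the divisor of~$\varphi$ is supported at the cusps and has bounded multiplicities. For an elliptic curve, $\varphi^*H^1(T;\Z)$ is a rank two sublattice of $H^1(\bar B;\Z)$ whose covolume in the Hodge metric equals $\deg\varphi$, and there are finitely many such sublattices.

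It remains to account for~$A_0$. Let $l:=\gamma!$, and let $\Gamma''\subset\Gamma$ be the preimage of $lH_1(B)$. The image $J\subset H_1(B)$ of $\Ker\varphi_*$ is a direct summand, so $J\cap lH_1(B)=lJ$. Since $J$ is mapped to~$A_0$ and $lA_0=0$, the subgroup~$H$ contains $\Gamma''\cap\Ker\varphi_*$. This is the toral subgroup defined by $B_{\Gamma''}\to B\to T$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th.groups}}
There are countably many toral subgroups, as they are kernels of homomorphisms from finite index subgroups to~$\Z^2$. Enumerate them as $N_1,N_2,\ldots$. If statement~(2) fails, there is a sequence $H_\nu\in\cS$ of finite index subgroups with $\gon(H_\nu)\le\gamma$ such that $H_\nu$ contains no conjugate of $N_1,\ldots,N_\nu$. (Each $N_i$ has finitely many conjugates, and they are all toral.) In particular, $[\Gamma:H_\nu]\to\infty$.

Let $K$ be given by Lemma~\ref{lem.limit}. Passing to the limit in Lemma~\ref{lem.return}, we obtain $\int p_t\,d\mu_K\ge c/(\gamma t)$ for all $t\ge1$. Hence $\sum_tp_t(K')=\infty$ for some conjugate $K'$ of~$K$, that is, the walk on the connected graph $K\backslash\Gamma$ is recurrent.

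The quotient of the normalizer of~$K$ by~$K$ acts on this graph freely, with finitely many orbits. By Theorem~\ref{th.Var}, there is a finite index subgroup $\Gamma'\subset\Gamma$ in which $K$ is normal with abelian quotient. Then the subgroups $H_\nu\cap\Gamma'$ are normal in~$\Gamma'$, with finite abelian quotients, and their gonality is at most $\gamma[\Gamma:\Gamma']$. By Lemma~\ref{lem.abelian} applied to $B_{\Gamma'}$, infinitely many of them contain the same toral subgroup. This contradicts the choice of the sequence.\qed

\section{The energy}\label{S.energy}

\subsection{The set-up}\label{s.setup}
In this section, the fibers of $\pi\colon U\to B$ are curves and $\Gamma\ne1$. Let $F$ be either $\C$ or a non-archimedean local field, of any characteristic. Let $\cB$ be the symmetric space or the Bruhat--Tits building of $\SL(n,F)$, respectively. It is a locally compact complete $\mathrm{CAT}(0)$ space. The group $\GL(n,F)$ acts on~$\cB$ by isometries, and the action of $\SL(n,F)$ is proper and cocompact.

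Fix a homomorphism $\rho\colon\Pi\to\SL(n,F)$ whose local eigenvalues are roots of unity. The pull-back of~$U$ to the universal covering $\tilde B$ has fundamental group~$\Pi$. Thus, $\rho$ defines a flat bundle with fiber~$\cB$ over this pull-back. By a \emph{section} we mean a section of this bundle, that is, a $\rho$-equivariant map to~$\cB$.

A locally Lipschitz section~$u$ pulls back the metric of~$\cB$ to a quadratic form defined almost everywhere. Let $Q=Q_u$ be the non-negative $(1,1)$-form given by
\[
Q(v,Jv)=\tfrac12\bigl(|du(v)|^2+|du(Jv)|^2\bigr).
\]
The energy of~$u$ on a curve is $\int Q$. On a surface with a K\"ahler form~$\omega$, it is $\int Q\wedge\omega$, up to a constant factor. For $x\in\tilde B$, let
\[
E_\rho(x)=E(x):=\inf\int_{U_x}Q_u,
\]
where the infimum is taken over all locally Lipschitz sections over the fiber~$U_x$.

This number is finite. To see this, it suffices to construct a section of finite energy near each puncture; it can then be extended, as $\cB$ is contractible. If $F$ is non-archimedean, the image of the meridian generates a bounded group and has a fixed point, so we can take a constant section. If $F=\C$, write this image as $\exp(X_s+X_n)$, the Jordan decomposition being taken in the exponent. In a Jordan basis, which we declare orthonormal, $X_s$ is skew-Hermitian. There is a real diagonal matrix $h$ commuting with~$X_s$ and such that $[h,X_n]=2X_n$. Let $o\in\cB$ be the point defined by this basis. On the half-cylinder $t\ge1$, $\theta\in\mathbb R/\Z$, the section
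\[
(t,\theta)\mapsto\exp\bigl(\theta(X_s+X_n)\bigr)\,t^{h/2}o
\]
has derivative $O(1/t)$, hence finite energy.

Let $\Delta\subset\tilde B$ be a small closed disk with coordinate~$x$, and let $U_\Delta$ be the part of the family over~$\Delta$. Near each component of~$D$, choose holomorphic coordinates $(x,z)$ such that $D=\{z=0\}$. Choose a smooth trivialization of~$\bar U$ over~$\Delta$ that preserves~$z$ near~$D$. It identifies nearby fibers by quasiconformal maps with distortion close to~$1$. Therefore, $E$ is continuous, and either $E\equiv0$ or $E>0$ everywhere.

\begin{proposition}[cf.\ \cite{KWZ}]\label{prop.energy}
Unless $E\equiv0$, the function $1/E$ is superharmonic on~$\tilde B$.
\end{proposition}

The statement is local, and we prove it on~$\Delta$. The idea is to apply the Siu--Sampson formula to a harmonic section over $U_\Delta$ that is almost minimizing on the fibers.

Let $S:=i\,dx\wedge d\bar x$. Take a large multiple of a K\"ahler form of~$\bar U$ and add $-i\partial\db(\chi\log\log|z|^{-2})$ for each component of~$D$, where $\chi$ is a cut-off function. We obtain a K\"ahler form $\omega$ on~$U_\Delta$ which is uniformly equivalent, under the trivialization, to the product of the flat metric on~$\Delta$ and a complete metric with hyperbolic cusps on the fiber.

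\subsection{Harmonic sections}

\begin{theorem}[see {\cite[Theorems~2.4 and~6.4]{GS}}]\label{th.GS}
A locally energy minimizing map~$u$ from a Riemannian manifold to a locally finite Euclidean building is locally Lipschitz. Outside a closed set $\mathrm{Sing}$ of Hausdorff codimension at least two, it is locally a harmonic map to an apartment. On each compact subdomain, there are Lipschitz functions $0\le\psi_j\le1$ vanishing near $\mathrm{Sing}$ and such that $\psi_j\to1$ outside $\mathrm{Sing}$ and $\int|\nabla\nabla u|\,|\nabla\psi_j|\to0$.
\end{theorem}

For $F=\C$, locally minimizing sections are smooth, and we let $\mathrm{Sing}=\varnothing$.

\begin{lemma}\label{lem.minimizer}
For each $\delta>0$, there is a number $\epsilon>0$ and a section~$u$ over~$U_\Delta$ which is locally energy minimizing for the K\"ahler form $\omega':=S+\epsilon\omega$ and satisfies
\begin{equation}\label{eq.min}
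\int_{U_\Delta}Q_u\wedge\omega'\le\int_\Delta E\,S+\delta.
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta'>0$. By quasiconformality and compactness, there is a finite smooth partition of unity $\{\lambda_j\}$ on~$\Delta$ and locally Lipschitz sections~$v_j$, independent of~$x$ in the trivialization, such that the energy of~$v_j$ on~$U_x$ is at most $E(x)+\delta'$ whenever $\lambda_j(x)\ne0$.

Let $u_0$ be the barycenter of the sections~$v_j$ with weights~$\lambda_j(x)$. The barycenter in a $\mathrm{CAT}(0)$ space is $1$-Lipschitz for the $L^1$ Wasserstein distance \cite[Theorem~6.3]{Sturm}. Hence, in any direction tangent to a fiber, $|du_0|^2\le\sum\lambda_j|dv_j|^2$. It follows that
\[
\int Q_{u_0}\wedge S\le\int_\Delta(E+\delta')S.
\]
The derivative of~$u_0$ along~$\Delta$ is bounded by a constant times $\max d(v_j,v_k)$. The functions $d(v_j,v_k)$ have finite Dirichlet integrals on the fiber. By Hardy's inequality, they are square integrable for the cusp measure $dt\,d\theta/t^2$. Thus, $\int Q_{u_0}\wedge\omega<\infty$, and $u_0$ satisfies~\eqref{eq.min} if $\delta'$ and then~$\epsilon$ are small enough.

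Now, minimize the energy for~$\omega'$ among the Sobolev sections equal to~$u_0$ over~$\partial\Delta$. For a minimizing sequence~$u_k$, the Poincar\'e inequality in the variable~$x$ bounds $d(u_k,u_0)$ in~$L^2$. Since $\cB$ is locally compact, a subsequence converges locally in~$L^2$. By the lower semicontinuity of the energy, the limit is a minimizer.
\end{proof}

\subsection{The Siu--Sampson formula}
Let $u$ and $\omega'$ be as in Lemma~\ref{lem.minimizer}, and put $Q:=Q_u$ and $e(x):=\int_{U_x}Q$.

\begin{lemma}\label{lem.Bochner}
For any smooth function $\phi\ge0$ with compact support in the interior of~$\Delta$, one has
\begin{equation}\label{eq.key}
\Bigl|\int_\Delta\phi_x\,e\,S\Bigr|^2\le\frac12\int_\Delta\phi_{x\bar x}\,e\,S\cdot\int_{U_\Delta}\phi\,Q\wedge\omega'.
\end{equation}
\end{lemma}

\begin{proof}
First, we compute outside $\mathrm{Sing}$. Let $\pair{\ ,\ }$ be the complex bilinear extension of the metric of the target, so that $Q=i\pair{\partial u\wedge\db u}$. Put
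\[
\beta:=i\,d_\nabla\partial u=-i\,d_\nabla\db u,\qquad\Theta:=-\pair{\beta\wedge\beta}.
\]
The form $\beta$ is a real vector valued $(1,1)$-form, and it is primitive since $u$ is harmonic. Differentiating, we get
\begin{equation}\label{eq.Sampson}
dQ=\pair{\beta\wedge du},\qquad i\partial\db Q=\Theta+i\pair{d_\nabla\beta\wedge\db u}\ge\Theta.
\end{equation}
The term dropped is the curvature term of the Siu--Sampson formula. It is non-negative for a symmetric space of non-compact type~\cite{Sampson} and vanishes for an apartment.

At a given point, choose a unitary coframe $\theta_1,\theta_2$ for~$\omega'$ such that $dx=c\theta_2$. Since $\omega'\ge S$, we have $|c|\le1$. Write
\[
\beta=i\bigl(a(\theta_1\wedge\bar\theta_1-\theta_2\wedge\bar\theta_2)+b\,\theta_1\wedge\bar\theta_2+\bar b\,\theta_2\wedge\bar\theta_1\bigr),\qquad\partial u=\eta_1\theta_1+\eta_2\theta_2,
\]
where $a$ is real. With $\vol:=\omega'^2/2$, we have
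\begin{gather*}
\Theta=2(|a|^2+|b|^2)\vol,\qquad Q\wedge\omega'=(|\eta_1|^2+|\eta_2|^2)\vol,\\
\partial Q\wedge i\,d\bar x=\bar c\bigl(\pair{a,\eta_2}-\pair{\bar b,\eta_1}\bigr)\vol.
\end{gather*}
Thus, identifying top degree forms with functions,
\begin{equation}\label{eq.CS}
|\partial Q\wedge i\,d\bar x|^2\le\tfrac12\,\Theta\cdot(Q\wedge\omega').
\end{equation}

Next, we justify integration by parts. Let $\zeta\ge0$ be a smooth function with compact support in the interior of~$U_\Delta$. Multiply the inequality in~\eqref{eq.Sampson} by $\zeta^2\psi_j$, where $\psi_j$ is as in Theorem~\ref{th.GS}, and integrate by parts once. Since $|dQ|\le C|\beta|\,|du|$ and $du$ is locally bounded, the term containing $d\psi_j$ tends to zero. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq.Caccioppoli}
\int\zeta^2|\beta|^2\le C\int|d\zeta|^2|du|^2.
\end{equation}
In particular, $\beta$ is locally square integrable. Repeating the argument with $\zeta\psi_j$, we obtain
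\begin{equation}\label{eq.parts}
\int\zeta\,\Theta\le-\int i\,d\zeta\wedge\db Q.
\end{equation}
Furthermore, $Q$ is locally bounded, $dQ$ is locally integrable, and $\mathrm{Sing}$ is a closed set of zero three-dimensional measure. Hence the first identity in~\eqref{eq.Sampson} holds across $\mathrm{Sing}$ in the sense of currents.

Since the fibers are complete, there are cut-off functions $\chi_k\nearrow1$, compactly supported along the fibers, with uniformly bounded gradients. Take $\zeta=\phi\chi_k$ and recall that $u$ has finite energy. By~\eqref{eq.Caccioppoli}, $\beta$ is square integrable over any compact subset of the interior of~$\Delta$. Hence both $Q$ and~$dQ$ are integrable over such a subset, and the terms containing $d\chi_k$ disappear as $k\to\infty$. Using~\eqref{eq.parts} and the Stokes formula, we arrive at
\begin{gather*}
\int\phi\,\Theta\le-\int i\,\partial\phi\wedge\db Q=\int i\,\partial\db\phi\wedge Q=\int_\Delta\phi_{x\bar x}\,e\,S,\\
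\int\phi\,\partial Q\wedge i\,d\bar x=-\int_\Delta\phi_x\,e\,S.
\end{gather*}
Now \eqref{eq.key} follows from~\eqref{eq.CS} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.energy}}
We have $e\ge E$ almost everywhere and $Q\wedge\omega'\ge Q\wedge S$. Therefore, \eqref{eq.min} implies that, as $\delta\to0$, the function $e$ tends to~$E$ in $L^1(\Delta)$ and $\int\phi\,Q\wedge\omega'$ tends to $\int\phi E\,S$. In the limit, \eqref{eq.key} becomes
\[
\Bigl|\int\phi_xE\,S\Bigr|^2\le\frac12\int\phi_{x\bar x}E\,S\cdot\int\phi E\,S.
\]
Taking for $\phi$ the translates of a mollifier, we see that the mollification $\tilde E$ of~$E$ satisfies $2|\tilde E_x|^2\le\tilde E\tilde E_{x\bar x}$. This is equivalent to $(1/\tilde E)_{x\bar x}\le0$. Since $E$ is continuous and positive, $1/E$ is a locally uniform limit of the superharmonic functions $1/\tilde E$.\qed

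\section{Proof of Theorems~\ref{th.ss} and~\ref{th.Liouville}}\label{S.ss}

\subsection{Characteristic polynomials}\label{s.char}
Let $\cO$ be the coordinate ring of the scheme~$X$ of \S\ref{s.reps}. By the Brauer--Nesbitt theorem, a semisimple representation~$\rho$ is determined by the characteristic polynomials of the elements $\rho(w)$, $w\in\Pi$. Since $\cO\otimes\cO$ is Noetherian, there is a finite set $V\subset\Pi$ such that two representations of rank~$r$ whose characteristic polynomials agree on~$V$ have the same characteristic polynomials on all of~$\Pi$.

For $g\in\Gamma$, choose a lift $\sigma\in\Aut\Pi$ of its monodromy. Let $I_g\subset\cO$ be the ideal generated by the coefficients of the polynomials
\[
\det\bigl(t-\rho(\sigma w)\bigr)-\det\bigl(t-\rho(w)\bigr),\qquad w\in\Pi,
\]
where $\rho$ is the tautological representation. This ideal vanishes at a representation if and only if $g$ fixes the class of its semisimplification.

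\begin{lemma}[see {\cite[Lemma~2.1]{BG}}]\label{lem.BG}
Given an infinite subset of a finitely generated integral domain~$R$, there is an embedding of~$R$ into a local field under which this subset becomes unbounded.
\end{lemma}

\subsection{Proof of Theorem~\ref{th.Liouville}}
We can assume that $\Gamma\ne1$ and that the fibers have positive dimension. First, we reduce the statement to a family of curves. Embed $\bar U$ into $B\times\PP^m$ and intersect it with a general linear subspace of the appropriate dimension. Over a Zariski open subset $B^\circ\subset B$, we obtain a family of smooth curves transversal to~$D$. By the Zariski--Lefschetz theorem~\cite{GM}, the fundamental group of the punctured curve maps onto~$\Pi$. This map is compatible with the monodromy and takes meridians to meridians. Thus, the restriction of~$\rho$ satisfies the same hypotheses and has an orbit of the same length. Removing a closed discrete set from $B_N$ preserves parabolicity. Hence, we can assume that the fibers are curves.

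Suppose that the orbit of~$\rho$ is infinite. Let $R\subset\Bbbk$ be the finitely generated ring generated by the entries of~$\rho$. By \S\ref{s.char}, there is an element $w\in V$ such that one of the coefficients of the characteristic polynomial of $\rho(\sigma w)$ takes infinitely many values as $\sigma$ runs over the lifts of the elements of~$\Gamma$. By Lemma~\ref{lem.BG}, these values are unbounded under some embedding of~$R$ into a local field~$F$. If $F=\mathbb R$, replace it with~$\C$.

Replace $\rho$ with $\rho\oplus(\det\rho)^{-1}$, so that \S\ref{S.energy} applies with $n=r+1$. By the Noether--Deuring theorem, representations defined over the fraction field of~$R$ and isomorphic over~$\Bbbk$ are isomorphic over this fraction field, hence over~$F$. Thus, $N$ fixes the class of~$\rho$ over~$F$.

The values of $E_\rho$ on the $\Gamma$-orbit of a base point $x_0\in\tilde B$ are the numbers $E_{\rho\circ\sigma}(x_0)$, and $E_\rho$ descends to~$B_N$. Since $B_N$ is parabolic, Proposition~\ref{prop.energy} implies that $E_\rho$ is a constant~$E_0$. Consequently, each $\rho\circ\sigma$ has a section over the fixed curve $U_{x_0}$ of energy at most $E_0+1$.

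Fix an immersion of a compact annulus into $U_{x_0}$ whose core represents the conjugacy class of~$w$. By Fubini's theorem and the Cauchy--Schwarz inequality, each of the above sections takes one of the circles of this annulus to a path of length at most $C(E_0+1)^{1/2}$, where $C$ does not depend on~$\sigma$. Thus, $\rho(\sigma w)$ moves some point of~$\cB$ by a bounded distance. The action of $\SL(n,F)$ being proper and cocompact, the elements $\rho(\sigma w)$ are conjugate into a fixed compact set. Hence their eigenvalues are bounded, which contradicts the choice of~$F$.\qed

\subsection{Proof of Theorem~\ref{th.ss}}\label{s.proof.ss}

\begin{lemma}\label{lem.parabolic}
If $N$ is toral, then $B_N$ is parabolic.
\end{lemma}

\begin{proof}
If $N$ has finite index, $B_N$ is an algebraic curve. Otherwise, $\varphi$ is non-constant and $B_N$ is a component of the fibered product of $B_{\Gamma'}$ and the universal covering $\C\to T$. After removing closed discrete sets, $B_N\to\C$ becomes a finite unramified covering. Given a positive superharmonic function on~$B_N$, its minimum over the fibers of this covering extends to a positive superharmonic function on~$\C$, which must be constant. Then the original function attains its minimum, so it is constant too.
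\end{proof}

By Theorem~\ref{th.main}(2), it suffices to bound the orbits of those representations in the statement whose class is fixed by one given toral subgroup~$N$.

Let $I\subset\cO$ be the ideal generated by all $I_g$, $g\in N$, and by the entries of the matrices $(\rho(m)^e-1)^r$, where $m$ runs over the meridians of~$D$. Let $\mathfrak p_1,\ldots,\mathfrak p_s$ be the minimal primes over~$I$. Denote by $\rho_j$ the semisimplification of the tautological representation over the algebraic closure of the fraction field of $\cO/\mathfrak p_j$.

The class of $\rho_j$ is fixed by~$N$, and its local eigenvalues are $e$-th roots of unity. By Theorem~\ref{th.Liouville} and Lemma~\ref{lem.parabolic}, the stabilizer $\Gamma_j$ of~$\rho_j$ has finite index. By definition, $I_g\subset\mathfrak p_j$ for all $g\in\Gamma_j$.

Now, let $\rho$ be as in the theorem, with $\Gamma_\rho\supset N$. The ideal~$I$ vanishes at~$\rho$, hence so does one of the~$\mathfrak p_j$. Since $\rho$ is semisimple, $\Gamma_\rho\supset\Gamma_j$. Thus, $[\Gamma:\Gamma_\rho]\le\max_j[\Gamma:\Gamma_j]$.\qed

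\subsection{Proof of Addendum~\ref{ad.lift}}
Consider the finitely many toral subgroups~$N$ given by Theorem~\ref{th.main}(2). For each of them, the locus in~$X$ of the representations with $\Gamma_\rho\supset N$ is constructible, see Corollary~\ref{cor.Noether}. Write it as a finite union of irreducible locally closed subsets. Let $p_0$ bound the characteristics of the generic points of all these subsets.

A representation in characteristic $p>p_0$ lies in a subset whose generic point has characteristic zero. The closure of this subset is the spectrum of a finitely generated domain, which embeds into~$\C$. The tautological representation over this domain is the required one. For the second statement, argue in the same way with the primes~$\mathfrak p_j$ of \S\ref{s.proof.ss}.\qed

\subsection{Proof of Corollary~\ref{cor.trigonal}}
Let $B=\PP^1\smallsetminus\{0,1,\infty\}$, with coordinate~$j$, and let $U_j$ be the complement in~$\C$ of the roots of the polynomial
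\[
y^3-3j(j-1)y+2j(j-1)^2,
\]
whose $j$-invariant equals~$j$. Then $\Pi=\fF$, and the monodromy is the standard epimorphism $\Gamma\to\PSL(2,\Z)\subset\Out\fF$. For the preimage $H\subset\Gamma$ of a finite index subgroup of the modular group, $\bar B_H$ is the corresponding modular curve.

By the Zariski--van Kampen theorem, a representation of $\pi^{\rm aff}(C)$ is fixed by the braid monodromy of~$C$. The image of this monodromy in the modular group is a finite index subgroup of genus zero, see~\cite{D0} and \cite[\S3.2]{D2}. (For an improper curve, the image is the same as for a proper model.) Hence $\gon(\Gamma_\rho)=1$.

Statement~(2) follows from Theorem~\ref{th.ss}. Statement~(1) follows from Addendum~\ref{ad.lift}, since the quotient of~$\Gamma$ by the intersection of the conjugates of a toral subgroup is virtually abelian.\qed

\subsection{Proof of Corollary~\ref{cor.Hurwitz}}
A component of the Hurwitz curve is the covering of the $\lambda$-line defined by the orbit of an epimorphism $\rho\colon\Pi\to\SL(r,\F_q)$, taken up to inner automorphisms. As a representation over $\bar\F_q$, this epimorphism is irreducible, and its local eigenvalues are $e$-th roots of unity. The normalizer of $\SL(r,\F_q)$ in $\GL(r,\bar\F_q)$ is generated by $\GL(r,\F_q)$ and the scalars. Therefore, the component covers $B_{\Gamma_\rho}$ with degree at most~$r$. Since the gonality of a curve is at least that of any curve that it dominates, the first statement follows from Theorem~\ref{th.ss}.

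The second statement follows from the theorem of Faltings and Frey~\cite{Frey}: a curve over a number field with infinitely many points of degree at most~$d$ has gonality at most~$2d$.\qed

\begin{thebibliography}{99}

\bibitem{AGV} M.~Ab\'ert, Y.~Glasner, and B.~Vir\'ag, \emph{Kesten's theorem for invariant random subgroups}, Duke Math. J. \textbf{163} (2014).

\bibitem{Abramovich} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996).

\bibitem{BS} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001).

\bibitem{BG} E.~Breuillard and T.~Gelander, \emph{A topological Tits alternative}, Ann. of Math. (2) \textbf{166} (2007).

\bibitem{CT} A.~Cadoret and A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I, II}, Duke Math. J. \textbf{161} (2012) and \textbf{162} (2013).

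\bibitem{Chen1} W.~Y. Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. (2) \textbf{199} (2024).

\bibitem{Chen2} W.~Y. Chen, \emph{Stable reduction and large Nielsen orbits on generalized Markoff surfaces}, arXiv:2610.16407.

\bibitem{D0} A.~Degtyarev, \emph{Dihedral coverings of trigonal curves}, Indiana Univ. Math. J. \textbf{61} (2012).

\bibitem{D1} A.~Degtyarev, \emph{The Alexander module of a trigonal curve}, arXiv:1008.2550.

\bibitem{D2} A.~Degtyarev, \emph{The Alexander module of a trigonal curve. II}, arXiv:1202.3896.

\bibitem{Dennin} J.~B. Dennin, Jr., \emph{The genus of subfields of $K(n)$}, Proc. Amer. Math. Soc. \textbf{51} (1975).

\bibitem{EHK} J.~Ellenberg, C.~Hall, and E.~Kowalski, \emph{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. \textbf{161} (2012).

\bibitem{Frey} G.~Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994).

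\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{GNY} A.~Grigor'yan, Yu.~Netrusov, and S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry IX, International Press, 2004.

\bibitem{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem{KWZ} I.~Kim, X.~Wan, and G.~Zhang, \emph{Plurisuperharmonicity of reciprocal energy function on Teichm\"uller space and Weil--Petersson metrics}, arXiv:1901.05048.

\bibitem{Korevaar} N.~Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. \textbf{37} (1993).

\bibitem{LY} N.~Looper and J.~W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

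\bibitem{Poonen} B.~Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. \textbf{14} (2007).

\bibitem{Raimbault} J.~Raimbault, \emph{On the convergence of arithmetic orbifolds}, arXiv:1311.5375.

\bibitem{Sampson} J.~H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. \textbf{49} (1986).

\bibitem{Stichtenoth} H.~Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Springer, 2009.

\bibitem{Sturm} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. \textbf{338} (2003).

\bibitem{Toledo} D.~Toledo, \emph{Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem{Ucer} M.~\"U\c{c}er, \emph{On the Alexander invariants of trigonal curves}, arXiv:2003.05802.

\bibitem{Woess} W.~Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

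\bibitem{Zograf} P.~Zograf, \emph{A spectral proof of Rademacher's conjecture for congruence subgroups of the modular group}, J. Reine Angew. Math. \textbf{414} (1991).

\end{thebibliography}

\end{document}
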